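\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Ball}{\mathfrak{B}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\renewcommand{\labelenumi}{(\roman{enumi})}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rmk}[defn]{Remark}
\theoremstyle{plain}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{ass}[defn]{Assumption}
\newtheorem{prop}[defn]{Proposition}
\numberwithin{equation}{section}

\title{Markovian Quadratic BSDE Systems with Bounded Data:\\ Triangularity or Indeterminacy}
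\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper concerns Markovian systems of quadratic BSDEs, and the associated parabolic systems, under the usual a priori boundedness condition. For a single equation, boundedness identifies the solution. We prove that for a system with bounded measurable data this remains true if and only if a linear change of unknowns makes the driver triangular. In every other case some terminal condition $g(W_T)$ has a continuum of bounded Markovian solutions, all smooth before time $T$. For irreducible systems much more holds: any compact family of smooth solutions of the parabolic system can be approximated, away from the initial time, by bounded solutions that share one initial value. The proof shows that the linearized equation amplifies in every direction of a suitable subspace, and realizes this amplification by rapid spatial oscillations. An application to equilibria with BMO market price of risk is given.
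\end{abstract}

\section{Introduction}
The subject of this paper is the uniqueness of bounded solutions to systems of quadratic BSDEs. A single equation of this kind describes the value process of an investor with power or exponential utility, see Hu, Imkeller and M\"uller \cite{HIM}. Frei, Mocha and Westray \cite{FMW} showed that the power utility equation has a continuum of solutions with square-integrable martingale part, of which only one gives the optimal strategy. They also found a sharp condition on a BMO market price of risk under which that solution is bounded. Boundedness matters because it makes the martingale part BMO, and the theory of Kazamaki \cite{Ka} then yields both uniqueness and verification. When several investors interact, the equation is replaced by a system. We ask for which systems boundedness still identifies the solution.

The scalar theory goes back to Kobylanski \cite{Ko}, and Peng \cite{Pe} listed its extension to systems as an open problem. Small terminal values were treated by Tevzadze \cite{Te}, while Frei and dos Reis \cite{FdR} gave a system with bounded data and no solution. For large data, uniqueness is known under diagonal, triangular and related structures, see Hu and Tang \cite{HT}, Jackson and \v Zitkovi\'c \cite{JZ}, Jackson \cite{Ja} as well as Fan, Hu and Tang \cite{FHT}. It can fail for linear systems with BMO coefficients \cite{JZ}. The work closest to ours is that of Wang \cite{Wa}. For a two-parameter family of two equations, Wang determined the parameters for which uniqueness holds, using path-dependent terminal values for the counterexamples.

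The Markovian theory looks much better. Building on Bensoussan and Frehse \cite{BF}, Xing and \v Zitkovi\'c \cite{XZ} proved existence and uniqueness for a large class of fully coupled systems with terminal condition $g(W_T)$, where $g$ is bounded and H\"older continuous. One might therefore attribute nonuniqueness to path dependence. For parabolic systems, however, bounded measurable data are critical under scaling. Small data of this kind are handled by Koch and Lamm \cite{KL}. For large critical data, nonuniqueness has been found in particular equations, by Germain, Ghoul and Miura \cite{GGM} for the harmonic map flow and by Coiculescu and Palasek \cite{CP} for the Navier--Stokes equations.

We make three contributions. The first, Theorem \ref{thm:class}, determines which systems have unique bounded solutions for all bounded measurable $g$. Under the a priori boundedness condition, and for any number of equations, these are exactly the systems that are triangular in some basis. Thus triangularity is necessary even for Markovian data and Markovian solutions. In particular, for the nontriangular systems in our class, the regularity assumption on $g$ in \cite{XZ} cannot be replaced by measurability.

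The second and main contribution is Theorem \ref{thm:flex}, which describes the extent of the failure. For an irreducible system, take any smooth solutions, however far apart they are. Then there is one bounded initial value from which solutions emerge that follow each of them as closely as we wish. This is a statement of the type known in fluid dynamics as an $h$-principle \cite{DS}, here for solutions that are smooth at all positive times. Thirdly, we apply it to the incomplete market of Kardaras, Xing and \v Zitkovi\'c \cite{KXZ}. There, one Markovian economy can have equilibria realizing every vector of certainty equivalents in a prescribed ball.

Several ideas in the proof have antecedents. Replacing independent angles by widely separated frequencies is the transference method of Bourgain \cite{Bo}, and lacunary data also drive the construction in \cite{CP}. That an expanding linearization produces nonuniqueness is used in \cite{Wa}. Our gauges are relatives of the extremal norms of Barabanov \cite{Ba} and of the convex functions of Kendall \cite{Ke}. The function spaces are those of Lei and Lin \cite{LL}.

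The text is arranged as follows. Section \ref{sec:main} states the results and treats triangular systems. Section \ref{sec:mean} introduces a nonlinear mean and relates it to oscillating initial values. In Section \ref{sec:growth} we prove that its linearization is unbounded in every direction, and in Section \ref{sec:common} we construct the solutions. Section \ref{sec:eq} contains the application. An appendix supplies the basic estimates for the Cauchy problem.

\section{Quadratic BSDEs and Parabolic Systems}\label{sec:main}
Fix $T\in(0,\infty)$ and a $d$-dimensional Brownian motion $W$ with its augmented filtration $(\mathcal F_t)$. The columns of $z\in\R^{n\times d}$ are denoted by $z_1,\dots,z_d$. We consider drivers
\begin{equation}\label{driver}
F(z)=\sum_{j,l=1}^dB_{jl}(z_j,z_l),
\end{equation}
where the $B_{jl}=B_{lj}$ are symmetric bilinear maps from $\R^n\times\R^n$ to $\R^n$. This includes every quadratic map when $d=1$, and every driver built from inner products of the rows of $z$. A general quadratic map differs from \eqref{driver} by a combination of $2\times2$ minors of $z$. The BSDE is
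\begin{equation}\label{BSDE}
dY_t=-F(Z_t)\,dt+Z_t\,dW_t,\qquad Y_T=\xi.
\end{equation}
A \emph{bounded solution} is a pair $(Y,Z)$ satisfying \eqref{BSDE}, with $Y$ bounded, continuous and adapted, $Z$ predictable and $\int_0^T|Z_t|^2dt<\infty$ a.s.

Let $\T^d=(\R/2\pi\Z)^d$ carry its normalized Lebesgue measure, written $|\cdot|$. The parabolic system associated with \eqref{BSDE} is
\begin{equation}\label{PDE}
\partial_tu=\tfrac12\Delta u+F(\nabla u).
\end{equation}
For $g\in L^\infty(\T^d;\R^n)$, a \emph{bounded solution with initial value $g$} is a bounded smooth solution $u$ on $(0,T]\times\T^d$ such that $\nabla u\in L^2((0,T)\times\T^d)$ and $u(t)\to g$ in $L^1$ as $t\downarrow0$.

Such a function gives a bounded solution of \eqref{BSDE} with $\xi=g(W_T)$, namely
\begin{equation}\label{markov}
Y_t=u(T-t,W_t),\qquad Z_t=\nabla u(T-t,W_t).
\end{equation}
Indeed, It\^o's formula applies on $[0,T)$. The density of $W_t$ on $\T^d$ is bounded for $t\ge T/2$, so $\E\int_0^T|Z_t|^2dt<\infty$ and $Y_t$ converges as $t\uparrow T$. The same bound shows that $Y_t-g(W_t)\to0$ and $g(W_t)\to g(W_T)$ in $L^1$. Distinct functions $u$ give distinct processes $Y$.

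Linear forms are written as row vectors. Our only structural hypothesis is the following.
\begin{ass}\label{ass}
There is a finite set $\B$ of linear forms on $\R^n$ such that every linear form is a nonnegative combination of elements of $\B$, and
\[
bz=0\ \Longrightarrow\ bF(z)\le0\qquad\text{for all }b\in\B,\ z\in\R^{n\times d}.
\]
\end{ass}
This is a weak form of the a priori boundedness condition (AB) of \cite{XZ}, which for our drivers asks that $bF(z)\le\frac12|bz|^2$.

\begin{defn}
A subspace $U\subset\R^n$ is \emph{invariant} if it is invariant under all the linear maps $B_{jl}(w,\cdot)$, $w\in\R^n$. The driver is \emph{irreducible} if $\{0\}$ and $\R^n$ are the only invariant subspaces. It is \emph{triangular on $U$} if these maps are simultaneously triangularizable on $U$, and \emph{triangular} if this holds for $U=\R^n$.
\end{defn}
So $F$ is triangular when, in a suitable basis, its $i$th component depends only on the first $i$ rows of $z$.

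\begin{thm}\label{thm:class}
Under Assumption \ref{ass} the following are equivalent.
\begin{enumerate}
\item The driver $F$ is triangular.
\item For every $\xi\in L^\infty(\mathcal F_T;\R^n)$, the BSDE \eqref{BSDE} has at most one bounded solution.
\item For every $g\in L^\infty(\T^d;\R^n)$, the system \eqref{PDE} has at most one bounded solution with initial value $g$.
\end{enumerate}
If they fail, then some $g$ has a continuum of bounded solutions.
\end{thm}

The implication from (i) to (ii) is essentially known, compare \cite{JZ}. The converse direction comes from the next theorem. A family of smooth functions indexed by a compact metric space $\Sigma$ is called \emph{continuous} if it is continuous for the $C^\infty$ topology.

\begin{thm}\label{thm:flex}
Let Assumption \ref{ass} hold and suppose that $F$ is not triangular. Let $U$ be an invariant subspace of least dimension on which $F$ is not triangular. Let $u^\sigma$, $\sigma\in\Sigma$, be smooth solutions of \eqref{PDE} on $[0,T]\times\T^d$ whose initial values form a continuous family and differ from one another by $U$-valued functions.

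Then for each $\eps\in(0,T)$ there are a function $g\in L^\infty(\T^d;\R^n)$, smooth outside a compact null set, and bounded solutions $\tilde u^\sigma$, \emph{all with initial value $g$}, such that
\[
|\tilde u^\sigma-u^\sigma|\le\eps\quad\text{on }[\eps,T]\times\T^d,\qquad\sigma\in\Sigma.
\]
Moreover, $\sigma\mapsto\tilde u^\sigma(T,0)$ is continuous.
\end{thm}
If $F$ is irreducible and $n\ge2$, then $U=\R^n$ and the differences of the initial values are unrestricted. The theorem is proved in Section \ref{sec:common}. Here we draw the consequences.

\begin{cor}\label{cor:ball}
Let Assumption \ref{ass} hold, with $F$ irreducible and $n\ge2$. For every $R>0$ there is $g\in L^\infty(\T^d;\R^n)$ such that, for each $y\in\R^n$ with $|y|\le R$, the BSDE \eqref{BSDE} with $\xi=g(W_T)$ has a bounded solution of the form \eqref{markov} with $Y_0=y$.
\end{cor}
\begin{proof}
Apply Theorem \ref{thm:flex} with $\eps\le1$ to the constant solutions $u^\sigma\equiv\sigma$, $|\sigma|\le R+1$. The map $\sigma\mapsto y+\sigma-\tilde u^\sigma(T,0)$ sends this ball continuously into itself, so it has a fixed point.
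\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
Assume (i), use a basis adapted to it, and write $Z^i$ for the rows of $Z$. For a bounded solution we have $|F^i(Z)|\le C\sum_{j\le i}|Z^j|^2$. It\^o's formula for $\exp(KY^i)$, with $K$ large, shows that $Z^i\cdot W$ is a BMO martingale if this holds for all $j<i$. Hence it holds for all $i$.

Let $(Y',Z')$ be a second bounded solution whose first $i-1$ components agree with those of $(Y,Z)$. Then $F^i(Z)-F^i(Z')=\gamma\cdot(Z^i-Z'^i)$ with $|\gamma|\le C(|Z|+|Z'|)$. The stochastic exponential of a continuous BMO martingale is a uniformly integrable martingale (\cite{Ka} Theorem 2.3). So $Y^i-Y'^i$ is a bounded martingale under an equivalent measure, and it vanishes at $T$. By induction $Y=Y'$, which gives (ii).

Item (ii) implies (iii) by \eqref{markov}. If (i) fails, apply Theorem \ref{thm:flex} with $\eps<1/2$ to the constants $u^\sigma\equiv\sigma v$, where $\sigma\in[0,1]$ and $v\in U$ is a unit vector. The map $\sigma\mapsto\tilde u^\sigma(T,0)$ is continuous and not constant, so it takes a continuum of values.
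\end{proof}

\begin{rmk}
Assumption \ref{ass} cannot be omitted. Identify $\R^2$ with $\mathbb C$ and let $d=1$ and $F(z)=z^2/2$. This driver is irreducible. Yet $e^Y$ is a martingale for every bounded solution, and together with continuity this determines $Y$. We make no claim about drivers containing minors or nonpolynomial drivers, nor about existence for arbitrary data.
\end{rmk}

\section{Nonlinear Means and Rapid Oscillations}\label{sec:mean}
Let $\A$ be the Wiener algebra on $\T^d$, with norm $\|\phi\|_\A=\sum_k|\hat\phi(k)|$. For an interval $I$, let $\X_I$ be the space of bounded continuous maps $u:I\to\A$ with $\nabla u\in L^2(I;\A)$, normed by
\[
\|u\|_{\X_I}=\sup_{t\in I}\|u(t)\|_\A+\|\nabla u\|_{L^2(I;\A)}.
\]
Solutions of \eqref{PDE} in $\X_I$ are understood in the sense of Duhamel's formula. By Lemma \ref{lem:stab} they are unique, stable, and smooth after the initial time.

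\subsection{The Mean of a Periodic Function}
By Lemma \ref{lem:small} there are constants $\eps_0,C_0>0$ with the following property. For $\phi$ in the open set
\[
\Ball=\{\phi\in\A:\|\phi-\hat\phi(0)\|_\A<\eps_0\},
\]
the solution of \eqref{PDE} with initial value $\phi$ exists for all time and equals $m(\phi)+\Phi_\phi$, where $m(\phi)\in\R^n$ and
\begin{equation}\label{decay}
\|e^{t/4}\Phi_\phi\|_{\X_{[0,\infty)}}\le C_0.
\end{equation}
Both $m(\phi)$ and $e^{t/4}\Phi_\phi$ are smooth functions of $\phi$. We call $m(\phi)$ the \emph{mean} of $\phi$. It is unchanged by translations of $\T^d$, and $m(\phi+c)=m(\phi)+c$ for constants $c$.

For $k\in\Z^d\setminus\{0\}$ define a commutative product on $\R^n$ by
\[
w\circ_kv=L^k_wv=\frac2{|k|^2}\sum_{j,l}k_jk_lB_{jl}(w,v).
\]
The maps $L_w^k$ span the same space as the maps $B_{jl}(w,\cdot)$, so they have the same invariant subspaces. Assumption \ref{ass}, applied to $z=wk^\top$, gives
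\begin{equation}\label{AB}
bw=0\ \Longrightarrow\ b(w\circ_kw)\le0\qquad(b\in\B).
\end{equation}

\begin{lem}\label{lem:S}
Let $\phi\in\Ball$ be smooth.
\begin{enumerate}
\item There is a smooth matrix-valued function $S_\phi$ with $Dm(\phi)V=\int S_\phi V\,d\theta$. It depends smoothly on any parameter on which $\phi$ depends smoothly. Furthermore $\int S_\phi\,d\theta=I$, and each $S_\phi(\theta)$ preserves every invariant subspace.
\item For $\phi=\eps w\cos(k\cdot\theta)$ we have, uniformly in $\theta$ as $\eps\to0$,
\[
m(\phi)=\tfrac14\eps^2\,w\circ_kw+O(\eps^3),\qquad S_\phi(\theta)=I+\eps\cos(k\cdot\theta)L^k_w+O(\eps^2).
\]
\end{enumerate}
\end{lem}
\begin{proof}
Extend $Dm(\phi)$ to complex functions and let $e_k(\theta)=e^{ik\cdot\theta}$. Translation invariance gives
\[
Dm(\phi(\cdot+h))[e_kv]=e^{-ik\cdot h}Dm(\phi)[e_kv].
\]
The $h$-derivatives of the left side are bounded uniformly in $k$, because $\|e_k\|_\A=1$. So $Dm(\phi)[e_kv]$ decays rapidly in $k$, and so do its derivatives in any parameter. This defines $S_\phi$. The identity $\int S_\phi=I$ follows from $m(\phi+c)=m(\phi)+c$. The linearization of \eqref{PDE} preserves functions with values in an invariant subspace, which proves the last claim of (i).

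The first Picard iterate gives
\[
m(\phi)=\hat\phi(0)+\int_0^\infty\!\!\int F(\nabla e^{t\Delta/2}\phi)\,d\theta\,dt+O(\|\phi\|_\A^3)
=\hat\phi(0)+\tfrac12\sum_{k\ne0}\hat\phi(k)\circ_k\hat\phi(-k)+O(\|\phi\|_\A^3).
\]
This identifies the second derivative of $m$ at $0$, and (ii) follows.
\end{proof}

\subsection{Profiles and Controls}
A \emph{profile} of length $\ell$ is a smooth function $X:(\T^d)^\ell\to\R^n$. Put $X_\ell=X$ and define successively the partial means
\[
X_{j-1}(\theta_1,\dots,\theta_{j-1})=m\bigl(X_j(\theta_1,\dots,\theta_{j-1},\cdot)\bigr).
\]
The profile is \emph{admissible} if all these arguments of $m$ lie in $\Ball$. Its mean is then the constant $M(X)=X_0$. Admissibility is preserved by small perturbations in $C^\infty$, and $M$ is smooth along smooth families. By the chain rule,
\[
DM(X)V=\int S_XV\,d\theta,\qquad S_X(\theta)=\prod_{j=1}^\ell S_{X_j(\theta_1,\dots,\theta_{j-1},\cdot)}(\theta_j),
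\]
with the factors ordered from left to right.

A \emph{control} is an admissible profile $G$ with $M(G)=0$. For example, each smooth $\phi\in\Ball$ gives the control $\phi-m(\phi)$, which we call a \emph{step}. Adding dummy variables changes neither $M$ nor $S$. We use three operations on controls.

\emph{Concatenation.} If $G$ is a control and $G'(\theta,\cdot)$ is a smooth family of controls, then $G(\theta)+G'(\theta,\theta')$ is a control, with matrix $S_G(\theta)S_{G'(\theta,\cdot)}(\theta')$.

\emph{Damping.} Let $\psi_j=G_j-G_{j-1}$. For $\alpha\in[0,1]$ set $G^\alpha=\sum_j\bigl(\alpha\psi_j-m(\alpha\psi_j)\bigr)$, the mean in the $j$th term being taken in $\theta_j$. This is a smooth family of controls with $G^0=0$ and $G^1=G$.

\emph{Gluing.} Let $G_{(1)},\dots,G_{(r)}$ be controls of equal length. If $\rho_1,\dots,\rho_r$ are smooth $[0,1]$-valued functions of $\theta$ with disjoint supports, then $\sum_iG_{(i)}^{\rho_i(\theta)}$ is a smooth family of controls. It equals $G_{(i)}$ where $\rho_i=1$.

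\subsection{Realization by Initial Values}
The next result says that \eqref{PDE}, at positive times, hardly distinguishes a rapidly oscillating profile from its mean.

\begin{prop}\label{prop:real}
Let $u^\sigma\in\X_{[0,T]}$, $\sigma\in\Sigma$, be solutions whose initial values $g^\sigma$ form a continuous family. Let $X^\sigma(x,\theta)$ be a continuous family of smooth functions on $\T^d\times(\T^d)^\ell$. Suppose that each $X^\sigma(x,\cdot)$ is admissible with mean $g^\sigma(x)$, and is constant when $x$ lies outside a measurable set $K$. Let $\delta\in(0,T)$.

Then for all large integers $N_1$, and suitable integers $N_2,\dots,N_\ell$, there are solutions $\tilde u^\sigma\in\X_{[0,T]}$ with initial values $X^\sigma(x,N_1x,\dots,N_\ell x)$ such that, for all $\sigma$,
\begin{enumerate}
\item $\|\tilde u^\sigma-u^\sigma\|_{\X_{[\delta,T]}}\le\delta$,
\item $\sup|\tilde u^\sigma|\le\max\{\sup|u^\sigma|,\ \sup|g^\sigma|+\ell C_0\}+\delta$,
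\item $\sup_t\|\tilde u^\sigma(t)-u^\sigma(t)\|_{L^1}+\|\nabla(\tilde u^\sigma-u^\sigma)\|_{L^2((0,T)\times\T^d)}\le2\ell C_0|K|^{1/2}+\delta$.
\end{enumerate}
\end{prop}
\begin{proof}
It suffices to treat $\ell=1$. In general one applies that case successively to the functions $X_j^\sigma(x,N_1x,\dots,N_{j-1}x,\cdot)$, noting that $|X_j-X_{j-1}|\le C_0$. We drop $\sigma$ from the notation. All estimates are uniform in $\sigma$, since the $u^\sigma$ form a compact subset of $\X_{[0,T]}$ by Lemma \ref{lem:stab}.

Let $\Phi(\tau,x,\cdot)=\Phi_{X(x,\cdot)}(\tau)$. For any function $\Psi(\tau,x,\theta)$ write $\Psi_N(t,x)=\Psi(N^2t,x,Nx)$. Then $\bar u=u+\Phi_N$ has initial value $X(x,Nx)$. Put
\[
P=N(\nabla_\theta\Phi)_N,\qquad P'=(\nabla_x\Phi)_N.
\]
Since $\Phi$ solves \eqref{PDE} in $(\tau,\theta)$, the residual $\mathcal R=\partial_t\bar u-\frac12\Delta\bar u-F(\nabla\bar u)$ is
\[
\mathcal R=F(\nabla u)+F(P)-F(\nabla u+P+P')-N(\nabla_x\!\cdot\!\nabla_\theta\Phi)_N-\tfrac12(\Delta_x\Phi)_N.
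\]

The map $x\mapsto e^{\tau/4}\Phi(\cdot,x,\cdot)$ is smooth with values in $\X_{[0,\infty)}$, so its Fourier coefficients decay rapidly. Moreover $x\mapsto e^{ij\cdot x}\psi(Nx)$ has the same norm in $\A$ as $\psi$. Hence there is a function $f$, with $e^{\tau/4}f\in L^2(0,\infty)$, such that
\begin{align*}
\|P(t)\|_\A+\|N(\nabla_x\!\cdot\!\nabla_\theta\Phi)_N(t)\|_\A&\le Nf(N^2t),\\
\|\Phi_N(t)\|_\A+\|P'(t)\|_\A+\|(\Delta_x\Phi)_N(t)\|_\A&\le Ce^{-N^2t/4}.
\end{align*}
The functions $Nf(N^2t)$ are bounded in $L^2$. They tend to zero in $L^1$, and in $L^2(s,T)$ for each $s>0$. Splitting the integral at $s$ therefore gives $\int_0^T\|\nabla u\|_\A\|P\|_\A\,dt\to0$. Also $P'\to0$ in $L^2(0,T;\A)$. Thus $\mathcal R\to0$ in $L^1(0,T;\A)$, while $\nabla\bar u$ stays bounded in $L^2(0,T;\A)$. By Lemma \ref{lem:stab}, $\tilde u$ exists for large $N$ and
\[
\|\tilde u-u-\Phi_N\|_{\X_{[0,T]}}\to0.
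\]

Item (i) follows at once. For (ii), choose $s>0$ with $|u-g|\le\delta/2$ on $[0,s]\times\T^d$. Then use $|\Phi_N|\le C_0$ on $[0,s]$, and the uniform convergence $\Phi_N\to0$ on $[s,T]$. For (iii), note that $\Phi_N$ and $P$ vanish for $x\notin K$. By \eqref{decay}, $|\Phi_N|\le C_0$ and $\int_0^T|P(t,x)|^2dt\le C_0^2$ for every $x$.
\end{proof}

\section{Growth of the Linearized Mean}\label{sec:growth}
From now on $F$ and $U$ are as in Theorem \ref{thm:flex}. For $y\in\R^n$ and $p\in U^*$ define
\[
J_G(y,p)=\int\bigl(1-|y+G(\theta)|\bigr)^+\,|pS_G(\theta)|\,d\theta,\qquad H(y,p)=\sup_GJ_G(y,p).
\]
Here $S_G$ is restricted to $U$ and the supremum is over all controls. So $H$ measures the amplification that can be achieved while steering $y$ into the unit ball.

\begin{prop}\label{prop:H}
We have $H(y,p)=\infty$ for all $y\in\R^n$ and $p\in U^*\setminus\{0\}$.
\end{prop}
This follows from Lemmas \ref{lem:gauge} and \ref{lem:nogauge} below. The first shows that a finite value of $H$ forces an algebraic structure. The second shows that Assumption \ref{ass} excludes it.

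\subsection{Gauges}
A \emph{block} is a quotient $E=U_1/U_0$ of invariant subspaces $U_0\subsetneq U_1$ with no invariant subspace strictly between them. The maps $L^k_w$ act on $E$.

\begin{defn}
A \emph{gauge} on a block $E$ consists of a linear form $a$ on $\R^n$, a norm $Q$ on $E^*$ and a basis of $E^*$, such that the following hold for all $k$ and all $w\in\R^n$.
\begin{itemize}
\item[(G1)] $Q(pe^{tD})\le Q(p)$ for all $p\in E^*$ and $t\ge0$, where
\[
D=D_k(w)=(aw)L_w^k+\tfrac12\bigl((aw)^2-a(w\circ_kw)\bigr)I.
\]
\item[(G2)] If $aw=0$ and $a(w\circ_kw)\le0$, then $pL^k_w\in\R p$ for each element $p$ of the basis.
\end{itemize}
\end{defn}

We first record two properties of $H$. Each $J_G$ is continuous and is a seminorm in $p$. So $H$ is lower semicontinuous, and $H(y,\cdot)$ is a seminorm with values in $[0,\infty]$.

\begin{lem}\label{lem:H}
\begin{enumerate}
\item For every control $G$,
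\[
\int H\bigl(y+G(\theta),pS_G(\theta)\bigr)\,d\theta\le H(y,p).
\]
\item We have $H(y,p)>0$ for $p\neq0$. There is $c>0$ such that $H(y,p)\ge cH(y',p)$ whenever $|y-y'|\le1$.
\end{enumerate}
\end{lem}
\begin{proof}
By the Lindel\"of property, $H=\sup_iJ_{G_{(i)}}$ for a sequence of controls. Put $f_i(\theta)=J_{G_{(i)}}(y+G(\theta),pS_G(\theta))$ and fix $r$. Choose disjoint compact sets $K_1,\dots,K_r$ of total measure close to one, with $f_i=\max_{j\le r}f_j$ on $K_i$. Glue the $G_{(i)}$ using functions equal to one on $K_i$, and concatenate $G$ with the result. This gives $H(y,p)\ge\sum_i\int_{K_i}f_i$. Hence $H(y,p)\ge\int\max_{j\le r}f_j$, and (i) follows by monotone convergence.

For (ii), fix $y$ and $k$, and concatenate $r$ copies of the step given by $-r^{-1}y\cos(k\cdot\theta)$. By Lemma \ref{lem:S}, for large $r$ the resulting control satisfies $|y+G(0)|<1$ and $S_G(0)$ is invertible. So $J_G(y,p)>0$ for $p\ne0$. By compactness, $H(y,p)\ge c|p|$ for $|y|\le2$. Inserting this bound into (i) yields $H(y,p)\ge cJ_G(y',p)$ for every control $G$.
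\end{proof}

\begin{lem}\label{lem:gauge}
If $H(y,p)<\infty$ for some $y$ and some $p\ne0$, then a block of dimension at least two carries a gauge.
\end{lem}
\begin{proof}
\emph{Step 1: the block.} By Lemma \ref{lem:H}(ii), the subspace $\mathcal L=\{p:H(y,p)<\infty\}$ does not depend on $y$. If $p\in\mathcal L$, then Lemma \ref{lem:H}(i) gives $pS_\phi(\theta)\in\mathcal L$ for almost all $\theta$, hence for all $\theta$. By Lemma \ref{lem:S}(ii), $pL_w^k\in\mathcal L$ for all $w$ and $k$.

Choose a minimal nonzero subspace of $\mathcal L$ that is stable under all the $L^k_w$. It is the dual $E^*$ of a block $E=U/U_0$. By the choice of $U$, the driver is triangular on $U_0$ but not on $U$. Therefore $\dim E\ge2$. From now on $p$ ranges over $E^*$, and $p_0\in E^*$ is a fixed unit vector.

\emph{Step 2: comparison of norms.} We claim that the norms $H(y,\cdot)/H(y,p_0)$ are equivalent to $|\cdot|$ uniformly in $y$. Otherwise, along some sequence $y_i$, the norms $H(y_i,\cdot)$ divided by their maxima on the unit sphere converge to a nonzero seminorm $H_\infty$ with nonzero kernel. For each step with values in the unit ball, Lemma \ref{lem:H} gives
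\[
H_\infty(p)\ge c\int H_\infty(pS_\phi(\theta))\,d\theta.
\]
As in Step 1, the kernel is then stable under all the $L_w^k$. This contradicts the minimality of $E^*$.

\emph{Step 3: separation of variables.} For $p\ne0$ let
\[
h(y,p)=\int_{[0,1]^n}\log H(y+x,p)\,dx,
\]
and put $e^{h(y,0)}=0$. By Lemma \ref{lem:H}(ii) and Step 2, $h$ is Lipschitz on the product of $\R^n$ and the unit sphere. Also $h(y,sp)=h(y,p)+\log|s|$. H\"older's inequality and Lemma \ref{lem:H}(i) give, for every step $G$,
\begin{equation}\label{super}
\int e^{h(y+G(\theta),\,pS_G(\theta))}\,d\theta\le e^{h(y,p)}.
\end{equation}

Define $(\tau_xh)(y,p)=h(x+y,p)-h(x,p_0)$. Let $\mathcal K$ be the closed convex hull of $\{\tau_xh:x\in\R^n\}$ for locally uniform convergence. It is compact by the Arzel\`a--Ascoli theorem. Its elements satisfy \eqref{super}, by H\"older's inequality and Fatou's lemma. The $\tau_x$ are commuting continuous affine maps of $\mathcal K$ into itself. By the Markov--Kakutani theorem they have a common fixed point $h_*$, so that
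\[
h_*(x+y,p)=h_*(x,p_0)+h_*(y,p).
\]
Thus $h_*(x,p_0)=ax$ for a linear form $a$, and $e^{h_*(y,p)}=e^{ay}\tilde Q(p)$. Here $\tilde Q$ is even, homogeneous and comparable to $|p|$.

Let $Q(p)$ be the infimum of $\sum_i\tilde Q(p_i)$ over finite decompositions $p=\sum_ip_i$. This is a norm. Applying \eqref{super} to each $p_i$ shows that, for every step $G$,
\begin{equation}\label{superQ}
\int e^{aG(\theta)}Q\bigl(pS_G(\theta)\bigr)\,d\theta\le Q(p).
\end{equation}

\emph{Step 4: small steps.} Take the step $G$ given by $\eps w\cos(k\cdot\theta)$. Lemma \ref{lem:S} and $\int S_G=I$ give
\[
\int e^{aG}S_G\,d\theta=I+\tfrac12\eps^2D_k(w)+O(\eps^3).
\]
By \eqref{superQ} and Jensen's inequality this matrix is a contraction for $Q$. Raising it to the power $\lfloor2t/\eps^2\rfloor$ and letting $\eps\to0$ proves (G1).

Let $|\cdot|_0$ be the Euclidean norm whose unit ball is the ellipsoid of least volume containing the unit ball of $Q$. Then $|\cdot|_0\le Q$, and by John's theorem \cite{Jo} the points with $|p|_0=Q(p)=1$ span $E^*$. Choose the basis among them.

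Suppose that $aw=0$ and $a(w\circ_kw)\le0$. Then $aG\ge-O(\eps^3)$, so \eqref{superQ} gives $\int|pS_G|_0\le1+O(\eps^3)$ for each basis element $p$. On the other hand, Taylor's formula and $\int S_G=I$ give
\[
\int|pS_G|_0\,d\theta=1+\tfrac14\eps^2\bigl|(pL^k_w)^\perp\bigr|_0^2+O(\eps^3),
\]
where $\perp$ denotes the component orthogonal to $p$. This proves (G2).
\end{proof}

\subsection{Nonexistence of Gauges}
We use the following fact, see Kaplan and Yorke \cite{KY}. Every quadratic map $f$ of a nonzero finite-dimensional real vector space into itself has a \emph{fixed direction}, that is, a vector $x\neq0$ with $f(x)\in\R x$. Otherwise $f/|f|$ would be an even map of the sphere homotopic to the identity, whereas even maps have even degree.

\begin{lem}\label{lem:nogauge}
Under Assumption \ref{ass}, no block of dimension at least two carries a gauge.
\end{lem}
\begin{proof}
Suppose that $E=U_1/U_0$ is such a block and carries a gauge. We omit $k$ from the notation, and each statement holds for every $k$. Assumption \ref{ass} is used only through \eqref{AB}.

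\emph{Step 1: reduction to $U_0=\{0\}$.} The products descend to $\R^n/U_0$, and the action of $L_w$ on $E$ depends only on the class of $w$. We check that \eqref{AB} and the gauge descend as well.

Consider the cone of all $c\in[0,\infty)^\B$ such that $b_c=\sum_bc_bb$ vanishes on $U_0$. Every linear form on the quotient is a nonnegative combination of the $b_c$, with $c$ running over generators of the finitely many extreme rays. Fix such a $c$, with support $\B'$. By extremality, every linear relation among the restrictions $b|_{U_0}$, $b\in\B'$, is a multiple of $c$. Hence the map $v\mapsto(bv)_{b\in\B'}$ sends $U_0$ onto $c^\perp$. If $b_cw=0$, we can therefore change $w$ by an element of $U_0$ so that $bw=0$ for all $b\in\B'$. Then $b_c(w\circ w)\le0$. So \eqref{AB} holds on the quotient.

By Carath\'eodory's theorem we can write $a=\bar a+\sum_{b\in\B''}c_bb$, where $\bar a$ vanishes on $U_0$, $c_b\ge0$, and the restrictions $b|_{U_0}$, $b\in\B''$, are linearly independent. Each class modulo $U_0$ contains a vector $w$ with $bw=0$ for all $b\in\B''$. For this $w$ we have $\bar aw=aw$ and $\bar a(w\circ w)\ge a(w\circ w)$. So (G1) and (G2) hold with $\bar a$ in place of $a$. We may thus assume that $E$ is a minimal nonzero invariant subspace of $\R^n$.

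\emph{Step 2: degenerate vectors.} If $a=0$, then by (G2) the kernel of a basis element is an invariant hyperplane of $E$, which is impossible. So $a\ne0$. We claim that
\begin{equation}\label{degen}
av=0,\ \ a(v\circ v)=0\quad\Longrightarrow\quad(aw)L_v=a(w\circ v)I\ \text{ on $E$, for all }w\in\R^n.
\end{equation}
Indeed, $D(w+sv)=D(w)+sD'$ with $D'=(aw)L_v-a(w\circ v)I$. Use (G1) at time $t/|s|$ and let $s\to\pm\infty$. This shows that $e^{tD'}$ is a contraction for all real $t$. By (G2), $D'$ is diagonalizable with real eigenvalues. Hence $D'=0$.

\emph{Step 3: $a$ does not vanish on $E$.} Suppose it does. Since $E$ is invariant, \eqref{degen} applies to all $v\in E$ and gives $E\circ E=\{0\}$. Pick $b\in\B$ not vanishing on $E$. For $w\in\ker b$ and $v\in E\cap\ker b$, apply \eqref{AB} to $w+sv$. We get $b(w\circ w)+2s\,b(w\circ v)\le0$ for all real $s$, so $b(w\circ v)=0$. As $\R^n=\ker b+E$, the hyperplane $E\cap\ker b$ of $E$ is invariant, a contradiction.

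From here on we fix one $k$ and work inside $E$. By (G1), for $w\in E$ every eigenvalue $\mu$ of $L_w$ on $E$ satisfies
\begin{equation}\label{spec}
(aw)^2+2(aw)\re\mu\le a(w\circ w).
\end{equation}
In particular, $a(w\circ w)\ge0$ on $E\cap\ker a$.

\emph{Step 4: $a(v\circ v)>0$ for all nonzero $v\in E\cap\ker a$.} The vectors $v\in E\cap\ker a$ with $a(v\circ v)=0$ form a proper subspace $E_0$ of $E$. By \eqref{degen}, $L_v$ is a multiple of the identity on $E$ for $v\in E_0$.

Suppose that $E_0\neq\{0\}$. Apply the fixed direction property on a complement of $E_0$, composing the square with the projection along $E_0$. We find $x\notin E_0$ with $x\circ x=\nu x+v_0$, where $\nu\in\R$ and $v_0\in E_0$. If $ax=0$, then $x\in E_0$. So we may normalize $ax=1$, and then $a(x\circ x)=\nu$.

Let $v=v_0$ if $v_0\ne0$, and otherwise let $v$ be any nonzero element of $E_0$. Since $L_xv=L_vx\in\R x$, the plane spanned by $x$ and $v$ is stable under $L_x$, with trace $\nu$. So $L_x$ has an eigenvalue with $\re\mu\ge\nu/2$. Now \eqref{spec} gives $1+\nu\le\nu$, which is absurd.

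\emph{Step 5: the square has at most one fixed direction in $E$, up to scaling.} Let $x\circ x=\nu x$ with $x\ne0$. By Step 4 we have $ax\neq0$, and we normalize $ax=1$. Then \eqref{spec} with $\mu=\nu$ gives $\nu\le-1$. So $e=x/\nu$ satisfies $e\circ e=e$ and $ae<0$.

Suppose that $e\ne e'$ are two such idempotents. Put $\beta=-ae>0$, $\beta'=-ae'>0$ and $s=\beta+\beta'$. The vector $v=\beta'e-\beta e'$ lies in $\ker a$, so
\[
0\le a(v\circ v)=-\beta\beta'\bigl(s+2a(e\circ e')\bigr).
\]
For $w=e+e'$ it follows that $a(w\circ w)=-s+2a(e\circ e')\le-2s$. But $aw=-s$ and $L_w(e-e')=e-e'$. Hence \eqref{spec} with $\mu=1$ gives $s^2-2s\le-2s$, a contradiction.

\emph{Step 6: there are two fixed directions.} Let $x_0\in E$ be one. Choose $b_1,b_2\in\B$ with $b_1x_0>0>b_2x_0$.

If $b_1$ and $b_2$ are proportional on $E$, then \eqref{AB} shows that the square maps $E\cap\ker b_1$ into itself. This nonzero subspace contains a fixed direction and does not contain $x_0$.

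Otherwise, extend $b_1,b_2$ by elements of $\B$ to a basis $(b_i)$ of $E^*$. Consider the simplex
\[
\Big\{x\in E:\ b_ix\ge0\text{ for all }i,\ \sum_ib_ix=1\Big\}.
\]
On it, \eqref{AB} implies $b_i(x\circ x)\le C\,b_ix$. So for small $\eps$ the map $x\mapsto x-\eps\,x\circ x$, followed by normalization, sends the simplex into itself. Brouwer's theorem provides a fixed direction in the simplex, which contains no multiple of $x_0$.

In both cases we contradict Step 5.
\end{proof}

\section{Solutions with a Common Initial Value}\label{sec:common}
Proposition \ref{prop:H} allows us to produce a given difference of means by a smaller difference of profiles, concentrated where the control has returned near the origin. Fix a smooth $\kappa:\R^n\to[0,1]$ that equals one for $|y|\le2$ and has support in $\{|y|<3\}$.

\begin{lem}\label{lem:round}
There are a control $G$, a number $\varrho>0$, a smooth $\chi:\T^d\to[0,1]$ with $|\supp\chi|<1/2$, and a smooth $U$-valued function $V(y,v,\theta)$, defined for $y\in\R^n$ and $v\in U$ with $|v|\le\varrho$, such that
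\begin{enumerate}
\item $|V(y,v,\theta)|\le|v|/2$,
\item for $|y|\le2$, the profile $G+V(y,v,\cdot)$ is admissible and has mean $v$,
\item $V(y,v,\theta)\ne0$ only if $\chi(\theta_1)=1$ and $|y+G(\theta)|\le2$.
\end{enumerate}
\end{lem}
\begin{proof}
For $y\in\R^n$ let $\mathcal C_y\subset U$ be the set of all vectors $DM(G')V'$. Here $G'$ is a control, and $V'$ is a smooth $U$-valued function with $|V'|\le1$ that vanishes unless $|y+G'|<1$. The support function of $\mathcal C_y$ dominates $H(y,\cdot)$. By Proposition \ref{prop:H}, the convex hull of $\mathcal C_y$ is all of $U$.

Choose points $y_1,\dots,y_J$ such that the open unit balls around them cover $\{|y|\le3\}$. Let $v_1,\dots,v_{n'}$ be an orthonormal basis of $U$. For each $i$ and $j$ write
\[
32n'J\,v_i=\sum_r\lambda_{ijr}\,DM(G_{ijr})V_{ijr}
\]
as a finite convex combination of elements of $\mathcal C_{y_j}$, with positive weights and controls of equal length.

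Choose disjoint closed slabs $K_{ijr}\subset\T^d$ of measure $\lambda_{ijr}/(4n'J)$. Their total measure is $1/4$. Take smooth $[0,1]$-valued functions as follows.
\begin{itemize}
\item The $\rho_{ijr}$ have disjoint supports, and $\rho_{ijr}=1$ on $K_{ijr}$.
\item Each $\zeta_{ijr}$ is supported in $K_{ijr}$ and has integral $\lambda_{ijr}/(8n'J)$.
\item The function $\chi$ equals one on all the slabs, and $|\supp\chi|<1/2$.
\end{itemize}
With $\theta=(\theta_1,\theta')$, define a control $G$ and linear maps $R_j$ on $U$ by
\[
G(\theta)=\sum_{i,j,r}G_{ijr}^{\rho_{ijr}(\theta_1)}(\theta'),\qquad (R_jv_i)(\theta)=\tfrac14\sum_r\zeta_{ijr}(\theta_1)V_{ijr}(\theta').
\]
The first partial mean of $G$ vanishes, so $S_G=S_{G_{ijr}}$ when $\theta_1\in K_{ijr}$. Hence $DM(G)R_jv=v$. Since the slabs are disjoint, $|R_jv|\le|v|/4$.

Let $R(y)=\sum_j\omega_j(y)R_j$, where $(\omega_j)$ is a smooth partition of unity near $\{|y|\le3\}$ subordinate to the unit balls around the $y_j$. Then $R(y)$ has the same two properties. Moreover, $R(y)v$ vanishes at $\theta$ unless $\chi(\theta_1)=1$ and $|y+G(\theta)|<2$.

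For small $w\in U$ the profile $G+R(y)w$ is admissible. Its mean lies in $U$, because $M(G)=0$ and $DM$ maps $U$-valued functions into $U$. The map $w\mapsto M(G+R(y)w)$ has derivative equal to the identity at $0$. By the inverse function theorem it has a smooth local inverse $w(y,v)$. This is defined for $|y|\le3$ and $|v|\le\varrho$ with a uniform $\varrho$, and satisfies $|w(y,v)|\le2|v|$. Set $V(y,v,\cdot)=\kappa(y)R(y)w(y,v)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flex}]
We construct solutions $u_i^\sigma\in\X_{[0,T]}$, $i\ge0$, starting from $u^\sigma_0=u^\sigma$. Their initial values have the form
\[
g^\sigma_i=y_i+v_i^\sigma,
\]
where $y_i$ is smooth and $(v_i^\sigma)$ is a continuous family of smooth $U$-valued functions. At the start, $y_0$ is any one of the $u^\sigma(0)$.

To pass from $i$ to $i+1$ we specify profiles and apply Proposition \ref{prop:real} with $\delta_i=2^{-i-1}\eps$. In the formulae for the new functions, $\theta$ stands for $(N_1x,\dots,N_\ell x)$, with the frequencies supplied by that proposition. Let $G,\varrho,\chi,V$ be as in Lemma \ref{lem:round}.

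\emph{First phase: making the differences small.} Fix $s\in(0,1]$ with $s\sup_{\sigma,x}|v_0^\sigma(x)|\le\varrho$. Use the profiles
\[
X^\sigma(x,\cdot)=y_i(x)+(1-s)v_i^\sigma(x)+G+V\bigl(0,sv_i^\sigma(x),\cdot\bigr).
\]
They are admissible with mean $g_i^\sigma(x)$, by Lemma \ref{lem:round}(ii). The new initial values are given by
\[
y_{i+1}=y_i+G(\theta),\qquad v_{i+1}^\sigma=(1-s)v^\sigma_i+V(0,sv^\sigma_i,\theta).
\]
Thus $|v_{i+1}^\sigma|\le(1-s/2)|v_i^\sigma|$. After a finite number $i_0$ of repetitions we have $|v^\sigma_{i_0}|\le\varrho$ for all $\sigma$.

\emph{Second phase: removing the differences.} For $i\ge i_0$ put $r_i=y_i-y_{i_0}$. We also carry a smooth function $\alpha_i:\T^d\to[0,1]$, starting from $\alpha_{i_0}=1$. We maintain $|v^\sigma_i|\le\varrho$ together with
\begin{equation}\label{inv}
v_i^\sigma(x)\neq0\ \Longrightarrow\ \alpha_i(x)=1\text{ and }|r_i(x)|\le2,\qquad\quad\alpha_i(x)>0\ \Longrightarrow\ |r_i(x)|\le3.
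\end{equation}
Use the profiles
\[
X^\sigma(x,\cdot)=y_i(x)+G^{\alpha_i(x)}+V\bigl(r_i(x),v_i^\sigma(x),\cdot\bigr).
\]
Where $v_i^\sigma(x)=0$, this is a constant plus a control. Elsewhere, \eqref{inv} and Lemma \ref{lem:round}(ii) apply. In both cases the profile is admissible with mean $g_i^\sigma(x)$. It is constant for $x$ outside $K_i=\supp\alpha_i$. Set
\[
y_{i+1}=y_i+G^{\alpha_i}(\theta),\qquad v^\sigma_{i+1}=V(r_i,v_i^\sigma,\theta),\qquad\alpha_{i+1}=\alpha_i\,\chi(N_1x)\,\kappa(r_{i+1}).
\]
Items (i) and (iii) of Lemma \ref{lem:round} show that \eqref{inv} and the bound on $v^\sigma_i$ persist.

The set $K_{i+1}$ is contained in $K_i\cap\{x:N_1x\in\supp\chi\}$. As $N_1\to\infty$, the measure of this intersection tends to $|K_i|\,|\supp\chi|$. We take $N_1$ so large that $|K_{i+1}|\le|K_i|/2$.

\emph{Passage to the limit.} The function $r_i$ changes only where $\alpha_i>0$. So \eqref{inv} gives $|r_i|\le3+\sup_{\alpha,\theta}|G^\alpha(\theta)|$, and the $g_i^\sigma$ are bounded uniformly in $i$ and $\sigma$. By Proposition \ref{prop:real}(ii), so are the $u_i^\sigma$.

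By Proposition \ref{prop:real}(i), $u_i^\sigma$ converges in $\X_{[\delta,T]}$ for each $\delta>0$, uniformly in $\sigma$. The limit $\tilde u^\sigma$ solves \eqref{PDE}, and it is smooth for $t>0$ by Lemma \ref{lem:stab}. It depends continuously on $\sigma$, and on $[\eps,T]\times\T^d$ it differs from $u^\sigma$ by at most $\sum_i\delta_i=\eps$.

Since $\sum_i|K_i|^{1/2}<\infty$, Proposition \ref{prop:real}(iii) shows that $u_i^\sigma$ converges in $C([0,T];L^1)$ and that $\nabla u_i^\sigma$ converges in $L^2$. Hence $\tilde u^\sigma$ is a bounded solution with initial value $\lim_ig_i^\sigma$. Outside $K_i$ we have $g_j^\sigma=y_i$ for all $j\ge i$ and all $\sigma$. The initial value is therefore the same for all $\sigma$, and it is smooth outside the compact null set $\bigcap_iK_i$.
\end{proof}

\section{Equilibria with BMO Market Price of Risk}\label{sec:eq}
We return to utility maximization, in the model of \cite{KXZ}. Let $d=2$. There is one risky asset, $S^\lambda=W^1+\int_0^\cdot\lambda_t\,dt$, where $\lambda\cdot W^1$ is a BMO martingale. Agent $i\in\{1,\dots,n\}$ has risk tolerance $\delta_i>0$ and a bounded endowment $\xi^i$, and maximizes the certainty equivalent
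\[
-\delta_i\log\E\Bigl[\exp\Bigl(-\frac1{\delta_i}\Bigl(\xi^i+\int_0^T\pi_t\,dS^\lambda_t\Bigr)\Bigr)\Bigr]
\]
over all $\pi$ for which $\pi\cdot W^1$ is a BMO martingale. The process $\lambda$ is an \emph{equilibrium} if the agents have optimal strategies that sum to zero. For bounded H\"older continuous functions of $W_T$ as endowments, \cite{XZ} gives a unique equilibrium within the class of continuous Markovian solutions.

\begin{cor}\label{cor:eq}
Let $n\ge2$, and fix the risk tolerances, $T>0$ and $R>0$. There are bounded endowments $\xi^i=g^i(W_T)$ with the following property. For every $c\in\R^n$ with $|c|\le R$ there is an equilibrium $\lambda$, a smooth function of $(t,W_t)$ for $t<T$, in which agent $i$ attains the certainty equivalent $c_i$.
\end{cor}
\begin{proof}
Let $\beta$ be the linear form with coefficients $\beta_i=\delta_i/\sum_j\delta_j$. Write $(\mu,\nu)$ for the columns of $z$, and put
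\[
F^i(z)=-\tfrac12\nu_i^2+\tfrac12\lambda^2-\lambda\mu_i,\qquad\lambda=\beta\mu.
\]
This driver has the form \eqref{driver} with $B_{12}=0$. Let $\B$ consist of $\beta$ and the negatives of the coordinate forms. Then $bF(z)\le\frac12|bz|^2$ for $b\in\B$, so Assumption \ref{ass} holds. For a bounded solution, the drift of $\sum_{b\in\B}e^{2bY}$ is at least a positive multiple of $|Z|^2$. Hence $Z\cdot W$ is a BMO martingale.

Let $(e_i)$ be the standard basis. Since $B_{22}(e_i,v)=-\frac12v_ie_i$, a nonzero invariant subspace contains some $e_i$. Since $B_{11}(w,e_i)=-\frac12\beta_iw$ for $w\in\ker\beta$, it also contains $\ker\beta$. So $F$ is irreducible.

Now take a bounded solution with $Y^i_T=\xi^i/\delta_i$, and set $\lambda=\beta\mu$. For a strategy $\pi=\delta_i\eta$, It\^o's formula gives
\[
\exp\Bigl(-Y_T^i-\int_0^T\eta\,dS^\lambda\Bigr)=e^{-Y^i_0}\,\mathcal E\bigl(-(\mu_i+\eta)\cdot W^1-\nu_i\cdot W^2\bigr)_T\,\exp\Bigl(\frac12\int_0^T(\mu_i+\eta-\lambda)^2dt\Bigr).
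\]
The stochastic exponential has expectation one by \cite{Ka} Theorem 2.3. Thus $\pi^i=\delta_i(\lambda-\mu_i)$ is optimal, with certainty equivalent $\delta_iY_0^i$. These strategies sum to zero. It remains to apply Corollary \ref{cor:ball} with radius $R/\min_i\delta_i$ and to rescale the components of $g$.
\end{proof}

\begin{rmk}
The two-player game in \cite{Wa} has $d=1$ and $F^i(z)=z^i(z^1+z^2)-\frac12\alpha_i(z^i)^2$. Assumption \ref{ass} holds with the coordinate forms and their negatives. The driver is triangular exactly when $bF(z)$ is a multiple of $(bz)^2$ for some $b\neq0$. This happens exactly when $(\alpha_1-1)(\alpha_2-1)=1$, which is the uniqueness criterion of \cite{Wa}. For all other parameters $F$ is irreducible. Corollary \ref{cor:ball} then shows that, for suitable payoffs $g(W_T)$, the values of the Markovian Nash equilibria fill any prescribed ball.
\end{rmk}

\appendix
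\section{The Cauchy Problem in the Wiener Algebra}
The facts collected here are standard, compare \cite{LL}. Suppose that $\partial_tv=\frac12\Delta v+f$ on an interval $I$ with left endpoint $t_0$. The function $|k|e^{-|k|^2t/2}$ has norm one in $L^2(0,\infty)$ for $k\ne0$, so Minkowski's inequality gives
\begin{equation}\label{lin}
\|v\|_{\X_I}\le2\bigl(\|v(t_0)\|_\A+\|f\|_{L^1(I;\A)}\bigr).
\end{equation}
Since $\A$ is a Banach algebra,
\begin{equation}\label{bilin}
\|F(P)-F(P')\|_{L^1(I;\A)}\le C\bigl(\|P\|_{L^2(I;\A)}+\|P'\|_{L^2(I;\A)}\bigr)\|P-P'\|_{L^2(I;\A)}.
\end{equation}

\begin{lem}\label{lem:stab}
For each $K>0$ there are $\delta_K,C_K>0$ with the following property. Let $\bar u\in\X_{[0,T]}$ satisfy
\[
\partial_t\bar u=\tfrac12\Delta\bar u+F(\nabla\bar u)+\mathcal R,\qquad\|\nabla\bar u\|_{L^2(0,T;\A)}\le K.
\]
Let $\phi\in\A$ and suppose that $\delta=\|\phi-\bar u(0)\|_\A+\|\mathcal R\|_{L^1(0,T;\A)}\le\delta_K$. Then \eqref{PDE} has a solution $u\in\X_{[0,T]}$ with $u(0)=\phi$ and $\|u-\bar u\|_{\X_{[0,T]}}\le C_K\delta$. Solutions in $\X_{[0,T]}$ are determined by their initial values and are smooth for $t>0$.
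\end{lem}
\begin{proof}
Divide $[0,T]$ into intervals on each of which $\|\nabla\bar u\|_{L^2(I;\A)}\le1/(16C)$, with $C$ as in \eqref{bilin}. Their number can be bounded in terms of $K$. The difference $v=u-\bar u$ must solve
\[
\partial_tv=\tfrac12\Delta v+F(\nabla\bar u+\nabla v)-F(\nabla\bar u)-\mathcal R.
\]
By \eqref{lin} and \eqref{bilin}, the Duhamel map is a contraction with constant $1/2$ on the ball of radius $1/(16C)$ in $\X_I$. For small data it has a fixed point there, with $\|v\|_{\X_I}\le4(\|v(t_0)\|_\A+\|\mathcal R\|_{L^1(I;\A)})$. Iterating over the intervals proves the first claim. The same estimates on short intervals give uniqueness.

For smoothness, repeat the contraction argument on a short interval after any starting time, taken to be $0$, with the $k$th Fourier coefficient weighted by $e^{\sqrt t|k|}$. These weights are submultiplicative in $k$, so \eqref{bilin} persists. The estimate \eqref{lin} persists with a larger constant, because $(\sqrt t-\sqrt s)|k|-\frac14(t-s)|k|^2\le1$ for $s\le t$. The length of the interval can be chosen uniformly for starting values in the compact set $u([0,T])\subset\A$. By uniqueness, $u$ is analytic in $x$ for $t>0$, and smoothness in $t$ follows from the equation.
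\end{proof}

\begin{lem}\label{lem:small}
There are $\eps_0,C_0>0$ such that, for $\phi\in\Ball$, the system \eqref{PDE} has a global solution $m(\phi)+\Phi_\phi$ with initial value $\phi$ that satisfies \eqref{decay}. The maps $\phi\mapsto m(\phi)\in\R^n$ and $\phi\mapsto e^{t/4}\Phi_\phi\in\X_{[0,\infty)}$ are smooth.
\end{lem}
\begin{proof}
Nonzero Fourier modes of the heat flow decay at rate at least $1/2$. So, for the part of $v$ with zero average, \eqref{lin} holds on $[0,\infty)$ with a larger constant after multiplying $v$ and $f$ by $e^{t/4}$. The estimate \eqref{bilin} also holds with this weight. For small $\eps_0$, the contraction principle gives a solution $u$ with $e^{t/4}\nabla u$ small in $L^2(0,\infty;\A)$. It depends smoothly on $\phi$ by the implicit function theorem. Put
\[
m(\phi)=\hat\phi(0)+\int_0^\infty\!\!\int F(\nabla u)\,d\theta\,ds.
\]
The average of $u(t)-m(\phi)$ is $-\int_t^\infty\!\int F(\nabla u)\,d\theta\,ds$, which is bounded by a constant times $e^{-t/4}$. This gives \eqref{decay} and the stated smoothness.
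\end{proof}

\end{document}
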